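\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sQ}{{}^{*}\mathbb{Q}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title[Irrationality of heights of curves]{Irrationality of Arakelov self-intersections and Gross--Schoen heights in pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

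\begin{abstract}
Consider a non-isotrivial family of curves of genus at least $2$ over $\BQ(t)$. We prove that the Arakelov self-intersection of the dualizing sheaf, and its admissible variant, are irrational for almost every integer value of $t$. The same holds for the Beilinson--Bloch height of the Gross--Schoen cycle, unless the Ceresa normal function is locally constant. More generally, we exclude algebraic relations of bounded degree among these numbers. In particular, in each genus $g\ge 3$ the Gross--Schoen heights of the curves over $\BQ$ span a $\BQ$-vector space of infinite dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: heights of curves and irrationality}
Let $C$ be a smooth projective curve of genus $g\ge2$ over $\Qbar$. Choose a number field $k$ over which $C$ has a stable model. We consider three real numbers, each divided by $[k:\BQ]$ so that it depends only on $C$:
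\begin{itemize}
\item the Arakelov self-intersection $\omega^2(C)$ of the dualizing sheaf;
\item Zhang's admissible self-intersection $\omega_a^2(C)$ \cite{Z93};
\item the Beilinson--Bloch height $h(C)$ of the canonical Gross--Schoen cycle on $C^3$ \cite{GS,Z10}.
\end{itemize}
Much is known about their size. The positivity of $\omega_a^2$ is the Bogomolov conjecture for curves \cite{Ul}, and Gao--Zhang \cite{GZ1} proved a height inequality for $h$ on a dense open subset of $\mathcal M_g$.

Far less is known about their arithmetic nature. One expects them to be transcendental whenever they are non-zero. For special curves there are explicit formulas: see \cite{BMM} in genus $2$, and \cite{LS}, where the height of the Ceresa cycle of a bielliptic Picard curve is reduced to a N\'eron--Tate height. For the members of a general family, we know of no earlier proof that even one of these numbers is irrational.

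\emph{The purpose of this paper is to prove irrationality for almost all members of an arbitrary pencil.} The method does not single out an individual curve, and it does not give transcendence.

\subsection{Setup and main results}\label{SubsectionResults}
Call a set $B$ of positive integers \emph{sparse} if there is a constant $M$ with the following property: for each $K$, all but finitely many of the intervals $[n,n+K]$ contain at most $M$ elements of $B$. A sparse set has density zero.

A normal function is \emph{locally constant} if it is locally represented by a flat section of the underlying real local system, that is, if its Betti rank is $0$.

\begin{thm}\label{ThmPencil}
Let $\cC\to U$ be a smooth projective family of curves of genus $g\ge2$ over a dense open subset $U$ of $\mathbb A^1_\BQ$.
\begin{enumerate}
\item[(i)] If the family is not isotrivial, then $\omega^2(\cC_n)$ and $\omega_a^2(\cC_n)$ are irrational for all positive integers $n$ outside a sparse set.
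\item[(ii)] If $g\ge 3$ and the Ceresa normal function is not locally constant, then the same holds for $h(\cC_n)$.
\end{enumerate}
\end{thm}

This is a special case of a result over an arbitrary base curve. Let $S$ be a smooth connected curve over $\BQ$, not necessarily geometrically connected. Let $t\colon S\to\mathbb A^1_\BQ$ be non-constant, and let $\cC\to S$ be a smooth projective family of curves of genus $g\ge2$. For an invariant $I$ of curves over $\Qbar$, put
\begin{equation}\label{EqTrace}
I(n):=\sum_{x\in S(\Qbar),\ t(x)=n}I(\cC_x).
\end{equation}
We consider the following hypothesis.

\smallskip
\noindent{\tt (Hyp)}: Either $I\in\{\omega^2,\omega_a^2\}$ and the family is not isotrivial, or $I=h$, $g\ge3$ and the Ceresa normal function is not locally constant on $S(\BC)$.
\smallskip

\begin{thm}\label{ThmMain}
Assume {\tt (Hyp)}. There is an integer $L\ge1$ with the following property. Let $k,D\ge1$, and let $W\subseteq\BC$ be a finite-dimensional $\BQ$-vector space. Then for all positive integers $n$ outside a sparse set, the point
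\[
\bigl(I(n),\,I(n+L),\,\dots,\,I(n+(k-1)L)\bigr)
\]
is not a zero of any non-zero polynomial of degree $\le D$ with coefficients in $W$.
\end{thm}

Theorem~\ref{ThmPencil} is the case $S=U$, $k=D=1$, $W=\BQ$. For $I=h$ the hypothesis cannot be weakened. If the normal function is locally constant, then the numbers $h(n)$ span a finite-dimensional $\BQ$-vector space; see \S\ref{SubsectionEnd}.

\begin{cor}\label{CorSpan}
For each $g\ge2$, the numbers $\omega_a^2(C)$, with $C$ a curve of genus $g$ over $\BQ$, span a $\BQ$-vector space of infinite dimension. So do the numbers $\omega^2(C)$ and, if $g\ge3$, the numbers $h(C)$.
\end{cor}

The proof shows that $I(n)$ is, up to the logarithms of finitely many fixed primes, a fixed rational expression in $\log n$, rational powers of $n$ and values of $G$-functions at $1/n$. The classical theorem on such values \cite{Ga,Bo,CC,An1} does not apply directly, because $\log n$ and the coefficients of the expression are not under control. We therefore consider many translates $n+e$ at once. They involve the same few uncontrolled numbers, and this bounds the number of relations among them.

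Several ingredients have precedents. Silverman \cite{Si} found analytic expansions of N\'eron--Tate heights on elliptic surfaces. The use of $G$-functions to exclude relations among periods is due to Andr\'e \cite{An1}; see also the recent work of Baldi--Binyamini--Urbanik \cite{BBU} on Hodge generic algebraic points. The potential in \S\ref{SubsectionPotential} is a version of Hain's biextension height \cite{Ha3}. The formula in \S\ref{SubsectionKZ} is an instance of Goncharov's principle \cite{Go} that integrals of Green functions describe the real Hodge structure of the fundamental group. We prove what we need of these last two.

\subsection{Organization of the paper}
In \S\ref{SectionG} we recall the facts about $G$-functions. In \S\ref{SectionCriterion} we prove an irrationality criterion. In \S\ref{SectionArch} we express the archimedean invariants of a curve through $G$-functions. Theorem~\ref{ThmMain} is proved in \S\ref{SectionProof}. Applications, including Corollary~\ref{CorSpan}, are in \S\ref{SectionApp}, and \S\ref{SectionDiscussion} discusses what remains open.

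\section{Quick summary on $G$-functions}\label{SectionG}

\subsection{A ring of germs}
A \emph{$G$-function} is a series $\sum a_mz^m\in\Qbar[[z]]$ that satisfies a linear differential equation over $\Qbar(z)$, such that the conjugates of $a_m$ and the least common denominator of $a_0,\dots,a_m$ grow at most exponentially. We refer to \cite{An1}. The $G$-functions form a differential ring which contains the algebraic series. It is stable under Hadamard products and under $z\mapsto z/(1+ez)$ for $e\in\BZ$. Each $G$-function is a $\Qbar$-linear combination of $G$-functions in $\BQ[[z]]$.

Let $T$ be a real variable tending to $+\infty$. Let $\cG_\BQ$ be the $\BQ$-span of the germs
\[
T^a(\log T)^jf(1/T),\qquad a\in\BQ,\quad j\ge0,\quad f\in\BQ[[z]]\text{ a $G$-function},
\]
and let $\cG$ be their $\BC$-span. Both are subrings of the polynomial ring $\cK[\log T]$, where $\cK$ is the field of convergent Puiseux series in $1/T$. Let $\cF$ be the fraction field of $\cG$. We use four properties.
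\begin{enumerate}
\item[(G1)] A non-zero element of $\cG$ is asymptotic to some $cT^a(\log T)^j$ with $c\neq0$. So it does not vanish for large $T$.
\item[(G2)] $\cG_\BQ$ is stable under $T\mapsto T+e$ for $e\in\BZ$.
\item[(G3)] $\cG$ is stable under complex conjugation, differentiation and integration.
\item[(G4)] Each element of $\cG$ satisfies a linear differential equation over $\BC(T)$. So it continues analytically along every path in $\BC$ which avoids a certain finite set.
\end{enumerate}
For (G2), write $T+e=T(1+e/T)$. For the last part of (G3), integrate term by term; this produces Hadamard products with the $G$-functions $\sum_{m\neq a+1}(a+1-m)^{-i}z^m$.

\subsection{Values}
The following theorem combines work of Galochkin, Bombieri and Chudnovsky--Chudnovsky; see \cite{Ga,Bo,CC} and \cite[Ch.~VI, VII]{An1}.

\begin{thm}\label{ThmG}
Let $f_1,\dots,f_\mu\in\BQ[[z]]$ be $G$-functions, linearly independent over $\BQ(z)$, whose $\BQ(z)$-span is stable under $d/dz$. Then $f_1(1/n),\dots,f_\mu(1/n)$ are linearly independent over $\BQ$ for all sufficiently large integers $n$.
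\end{thm}

\begin{cor}\label{CorG}
Let $f_1,\dots,f_d\in\BQ[[z]]$ be $G$-functions, algebraically independent over $\BQ(z)$, and let $D\ge1$. For all large $n$, the numbers $f_i(1/n)$ satisfy no non-zero polynomial relation of degree $\le D$ over $\BQ$.
\end{cor}
\begin{proof}
The monomials of degree $\le D$ in the $f_i$ and all their derivatives span a finite-dimensional $\BQ(z)$-space. Complete the monomials to a basis by adding some of the derivatives, and apply Theorem~\ref{ThmG}.
\end{proof}

\subsection{Periods}\label{SubsectionPeriods}
Picard--Fuchs equations over $\Qbar(T)$ are $G$-operators \cite[Ch.~V, Appendix]{An1}. At $T=\infty$ a $G$-operator has a basis of solutions which are finite sums of terms $T^a(\log T)^jf(1/T)$, with $a\in\BQ$ and $f$ a $G$-function \cite[\S3]{An2}. Hence $\cG$ contains the periods of algebraic de Rham classes in any smooth projective family over an open subset of $\mathbb A^1_{\Qbar}$. In particular, it contains the algebraic functions over $\Qbar(T)$.

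\section{An irrationality criterion}\label{SectionCriterion}
In this section we fix $\Phi\in\cF$ such that
\begin{equation}\label{EqLog}
\Phi(T)\sim c\log T\qquad\text{with }c\ne0 .
\end{equation}

\begin{lemma}\label{LemmaShift}
There is an integer $L\ge1$ with the following property. If the integers $e_1,\dots,e_m$ are at mutual distances $\ge L$, then $\Phi(T+e_1),\dots,\Phi(T+e_m)$ are algebraically independent over $\BC(T)$.
\end{lemma}
\begin{proof}
By (G4) there is $R>0$ such that $\Phi$ continues meromorphically along every path which avoids a certain finite subset of $\{|T|<R\}$. Take $L>2R$. Then the closed discs $D_i=\{|T+e_i|\le R\}$ are disjoint. Write $\Phi_i=\Phi(T+e_i)$.

Suppose that some $\Phi_j$ is a root of a monic polynomial over the field generated by $\BC(T)$ and the other $\Phi_i$. Continue this relation to a point of $\partial D_j$, along a path outside the open discs. For $i\ne j$ the function $\Phi_i$ is single-valued near $D_j$, and hence so are the coefficients of the polynomial. Thus $\Phi_j$ acquires only finitely many branches when we turn repeatedly around $\partial D_j$.

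This means that $\Phi$ is fixed by some power of the local monodromy at $\infty$. A further power fixes the finitely many Puiseux series occurring in $\Phi\in\cK(\log T)$, and translates $\log T$ by a non-zero constant. A periodic rational function is constant. So $\Phi\in\cK$, contrary to \eqref{EqLog}.
\end{proof}

\begin{thm}\label{ThmCriterion}
Let $L$ be as in Lemma~\ref{LemmaShift}. Let $\Lambda,W\subseteq\BC$ be finite-dimensional $\BQ$-vector spaces, and let $k,D\ge1$. Let $(a_n)$ be a sequence with $a_n-\Phi(n)\in\Lambda$ for all large $n$. Let $B$ be the set of $n$ for which $(a_n,a_{n+L},\dots,a_{n+(k-1)L})$ is a zero of a non-zero polynomial of degree $\le D$ with coefficients in $W$. Then $B$ is sparse.
\end{thm}
\begin{proof}
Choose a finitely generated field $F\subseteq\BC$, containing $\Lambda$ and $W$, such that $\Phi$ is a quotient of two $F$-linear combinations of elements of $\cG_\BQ$. Put $r=\trdeg(F/\BQ)$ and $q=r+2$.

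\smallskip
\noindent\emph{Claim.} If the integers $m_1,\dots,m_q$ are at mutual distances $\ge kL$, then only finitely many $n$ satisfy $n+m_j\in B$ for all $j$.
\smallskip

The claim implies the theorem. Indeed, fix $K$ and apply the claim to the finitely many such tuples in $[0,K]$. For large $n$, the set $B\cap[n,n+K]$ does not contain $q$ elements at mutual distances $\ge kL$. So it has at most $(q-1)kL$ elements.

Suppose that the claim fails for an infinite set of integers $n$. Choose a non-principal ultrafilter on this set, and let $\sQ\subseteq{}^*\BC$ be the corresponding ultrapowers of $\BQ$ and $\BC$. By (G1), sending a germ to the sequence of its values at $n$ defines an embedding of fields
\[
\ev\colon\cF\longrightarrow{}^*\BC .
\]
It is the identity on $\BC$, and $\ev(T)\in\sQ$.

Put $\Phi_{ij}=\Phi(T+m_j+iL)$ for $0\le i<k$ and $1\le j\le q$. By (G2), there are an integer $N$ and $G$-functions $f_1,\dots,f_s\in\BQ[[z]]$ such that
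\[
M_0:=F\bigl(T,(\Phi_{ij})_{i,j}\bigr)\subseteq M:=F\bigl(T^{1/N},\log T,f_1(1/T),\dots,f_s(1/T)\bigr).
\]
Let $d$ be the transcendence degree of $\BQ(z,f_1,\dots,f_s)$ over $\BQ(z)$. A non-zero polynomial over $\sQ$ is represented by a sequence of non-zero polynomials over $\BQ$ of bounded degree. So Corollary~\ref{CorG} gives
\begin{equation}\label{EqLower}
\trdeg\bigl(\sQ(\ev M)/\sQ\bigr)\ge d .
\end{equation}

We now bound the left side from above. We have $\trdeg(M/F(T))\le d+1$, and $\trdeg(M_0/F(T))=qk$ by Lemma~\ref{LemmaShift}. Hence
\begin{equation}\label{EqUpper1}
\trdeg\bigl(\sQ(\ev M)/\sQ(\ev M_0)\bigr)\le d+1-qk .
\end{equation}
Let $\alpha_{ij}\in{}^*\BC$ be the class of the sequence $(a_{n+m_j+iL})_n$. Since $\Lambda$ and $W$ have finite dimension, their ultrapowers lie in $\sQ(F)$. So $\alpha_{ij}-\ev\Phi_{ij}\in\sQ(F)$, and $\sQ(\ev M_0)$ is generated over $\sQ(F)$ by the $\alpha_{ij}$. For each $j$, the $k$ elements $\alpha_{ij}$ are algebraically dependent over $\sQ(F)$, because $n+m_j\in B$. Therefore
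\begin{equation}\label{EqUpper2}
\trdeg\bigl(\sQ(\ev M_0)/\sQ\bigr)\le r+q(k-1).
\end{equation}
The bounds \eqref{EqUpper1} and \eqref{EqUpper2} add up to $d+1+r-q=d-1$. This contradicts \eqref{EqLower}.
\end{proof}

\section{Archimedean invariants and $G$-functions}\label{SectionArch}
In this section $S$ is a smooth connected affine curve over $\Qbar\subseteq\BC$, with a finite \'etale map $t$ onto an open subset of $\mathbb A^1$. Let $\pi\colon\cC\to S$ be a smooth projective family of curves of genus $g\ge 2$, and put $\mathbb H=R^1\pi_*\BC$. Fix a \emph{branch} $x(T)$, that is, a continuous section of $t$ over the real half-line $T\gg0$. We restrict functions and sections to this branch. By \S\ref{SubsectionPeriods}, the ring $\BC[S]=\BC\otimes\Qbar[S]$ then maps to $\cG$.

\subsection{Variations built from $\mathbb H$}
Every local system on $S(\BC)$ corresponds to an algebraic vector bundle on $S_\BC$ with regular connection. For $\mathbb H$ this is the de Rham bundle. For an admissible variation of mixed Hodge structures (VMHS), the Hodge filtration consists of algebraic subbundles. They are generated by global sections, since $S$ is affine.

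\begin{lemma}\label{LemmaVMHS}
Let $\mathbb E$ be an iterated extension of direct summands of tensor powers of $\mathbb H$, and let $\cE$ be the corresponding algebraic bundle. Along the branch, the coordinates of any global section of $\cE$ in a flat frame belong to $\cG$.
\end{lemma}
\begin{proof}
Let $A(\cE)$ and $N(\cE)$ be the $\cG$-modules generated along the branch by the global sections and by the flat sections, respectively. We show that they are equal. Both are finite projective modules. Their formation is exact and commutes with tensor products and duals.

For $\mathbb H$ we have $A\subseteq N$ by \S\ref{SubsectionPeriods}. Both modules are self-dual under the cup product, so $A=N$. Equality passes to tensor powers and direct summands.

Now let $0\to\cE'\to\cE\to\cE''\to0$ be exact, and assume equality for $\cE'$ and $\cE''$. Given a flat section $y$ of $\cE$, choose $a\in A(\cE)$ with the same image in $\cE''$. Then $y-a$ is a section of $\cE'$, and its derivative $-\nabla_{d/dT}\,a$ lies in $A(\cE')=N(\cE')$. By (G3), $y-a\in N(\cE')=A(\cE')$. So $N(\cE)\subseteq A(\cE)$. This inclusion is an equality on the submodule and on the quotient, hence an equality.
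\end{proof}

\subsection{Potentials of the Betti form}\label{SubsectionPotential}
Let $(\mathbb V,Q)$ be a polarized rational variation of Hodge structures of weight $-1$, whose complex local system is a direct summand of a tensor power of $\mathbb H$. Let $\nu$ be an admissible normal function for $\mathbb V$, and let $0\to\mathbb V\to\mathbb E\to\BQ\to0$ be the associated VMHS.

Choose a global algebraic section $e_F$ of $F^0\cE$ lifting $1$. Choose also a local flat rational section $e_\BQ$ lifting $1$, and put $v=e_F-e_\BQ$. There is a unique real-analytic section $\beta$ of $\mathbb V_\BR$ such that $w:=v-\beta$ lies in $F^0$. If $v^-$ denotes the projection of $v$ to $\overline{F^0}$ along $F^0$, then
\begin{equation}\label{EqBeta}
\beta=v^-+\overline{v^-}.
\end{equation}

Let $\tau$ be a local coordinate, and denote covariant derivatives by subscripts. Then $\beta_{\bar\tau}=-w_{\bar\tau}$ lies in $F^0$, and $\beta_\tau=v_\tau-w_\tau$ lies in $F^{-1}$ by Griffiths transversality. These two vectors are conjugate, so $\beta_\tau$ has type $(-1,0)$. Fix the sign of $Q$ so that $Q(y,\bar y)=i\|y\|^2$ for $y$ of this type. The \emph{Betti form}
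\[
\omega_\nu=\|\beta_\tau\|^2\,i\,d\tau\wedge d\bar\tau
\]
is semi-positive. It vanishes identically if and only if $\nu$ is locally constant.

\begin{prop}\label{PropPotential}
Let $u$ be a smooth real function on $S(\BC)$ with at most logarithmic growth at each puncture. Assume that $i\partial\bar\partial u=\kappa\,\omega_\nu$ for some $\kappa\in\BR$. Then $u(x(T))\in\cF$.
\end{prop}
\begin{proof}
Consider the locally defined function
\[
P=\Ima\Bigl(Q(v,\beta)+\int Q(v,dv)\Bigr).
\]
The integral is holomorphic. As $F^0$ is isotropic, $Q(w,\beta_{\bar\tau})=0$. Hence
\[
\partial_\tau\partial_{\bar\tau}Q(v,\beta)=\partial_\tau Q(\beta,\beta_{\bar\tau})=Q(\beta_\tau,\beta_{\bar\tau})+Q(\beta,\beta_{\tau\bar\tau}).
\]
The last term is real, so $i\partial\bar\partial P=\omega_\nu$.

A change of $e_\BQ$ adds the same flat real vector $a$ to $v$ and to $\beta$. Up to a constant, the expression inside $\Ima$ then changes by $Q(v,a)+Q(a,\beta)+Q(a,v)=Q(a,\beta)$, which is real. So $P$ is well defined up to constants, and
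\[
\rho:=\partial(u-\kappa P)
\]
is a holomorphic $1$-form on $S(\BC)$.

Consider a sector at a puncture. There $v$ and the integral have polynomial growth, because the connection is regular. The projection $v\mapsto v^-$ is orthogonal for the Hodge metric. By Schmid's estimates \cite{Sc}, this metric is comparable to a flat one up to powers of a logarithm. So the harmonic function $u-\kappa P$ has polynomial growth on sectors, and so does its gradient. Therefore $\rho$ is meromorphic at the punctures, that is, $\rho\in\BC[S]\,dt$.

Finally, restrict to the branch and use a real flat frame. By Lemma~\ref{LemmaVMHS}, both $v$ and a basis of $F^0$ have coordinates in $\cG$. By \eqref{EqBeta}, (G3) and Cramer's rule, $\beta$ has coordinates in $\cF$. So $P\in\cF$. Hence $u=\kappa P+\int(\rho+\bar\rho)$ lies in $\cF$.
\end{proof}

\subsection{The Kawazumi--Zhang invariant}\label{SubsectionKZ}
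Let $C$ be a compact Riemann surface of genus $g$. Let $\omega_1,\dots,\omega_g$ be a basis of the holomorphic $1$-forms. Let $\omega^1,\dots,\omega^g$ be the antiholomorphic forms with $\int_C\omega_k\wedge\omega^j=\delta_k^j$. Then $\mu=\frac1g\sum\omega_j\wedge\omega^j$ is the Arakelov form. The Green function $g_C$ satisfies $\partial\bar\partial g_C(\cdot,y)=\pi i(\mu-\delta_y)$ and $\int g_C(\cdot,y)\mu=0$. The invariant $\varphi(C)$ of Kawazumi \cite{Ka} and Zhang \cite[\S2.5]{Z10} is a fixed constant multiple of
\begin{equation}\label{EqKZ}
\sum_{j,k}\int_{C\times C}g_C(x,y)\,(\omega_j\wedge\omega^k)(x)\,(\omega_k\wedge\omega^j)(y).
\end{equation}
We shall recover it from a mixed Hodge structure by linear algebra.

Fix $x_0\in C$. Let $J$ be the augmentation ideal of $\BZ[\pi_1(C,x_0)]$, and put $E=\mathrm{Hom}(J/J^4,\BC)$. By Chen's theorem, $E$ is the space of homotopy invariant iterated integrals of length $\le3$ on loops, without constant term. It carries a mixed Hodge structure \cite{Ha1}. The weight is the length, so $W_1=H^1(C,\BC)$ and $\mathrm{Gr}^W_m\subseteq H^1(C,\BC)^{\otimes m}$. An integral lies in $F^p$ if each of its terms contains at least $p$ forms of type $(1,0)$. Put
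\[
b_k^j=\omega_k\otimes\omega^j-\frac{\delta_k^j}{g}\sum_l\omega_l\otimes\omega^l,\qquad a_k=\sum_j\omega_j\otimes b_k^j .
\]

\begin{lemma}\label{LemmaKZ}
For each $k$ there are $I_k\in F^2E$ and $I_k'\in\overline{F^1}E$, both with image $a_k$ in $\mathrm{Gr}^W_3$, such that $I_k'-I_k\in W_1$. For any such choice, the number
\[
\sum_k\int_C(I_k'-I_k)\wedge\omega^k
\]
equals $i/\pi$ times \eqref{EqKZ}.
\end{lemma}
\begin{proof}
We first show that the number is independent of the choice. Two choices differ by $y\in F^2W_2$ and $y'\in\overline{F^1}W_2$ with $y'-y\in W_1$. Since $F^2\cap\overline{F^1}=0$ in $\mathrm{Gr}_2^W$, both lie in $W_1$. So $y=0$ and $y'$ is antiholomorphic, whence $y'\wedge\omega^k=0$.

Now we make a choice. Let $f_k^j$ be the smooth function with
\[
\partial\bar\partial f_k^j=\omega_k\wedge\omega^j-\delta_k^j\mu,\qquad f_k^j(x_0)=0 .
\]
The form $\sum_j\omega_j\wedge\bar\partial f_k^j$ has integral zero. So it equals $d\theta_k$ for a form $\theta_k$ of type $(0,1)$. Define iterated integrals
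\[
I_k=\int\Bigl(a_k+\sum_j\omega_j\otimes\partial f_k^j\Bigr),\qquad
I_k'=\int\Bigl(a_k-\sum_j\omega_j\otimes\bar\partial f_k^j+\theta_k\Bigr).
\]
They satisfy Chen's conditions for homotopy invariance. Indeed, the first two factors in each term of $a_k$ have wedge product zero. The wedge product of $b_k^j$ is cancelled by $d\partial f_k^j=-d\bar\partial f_k^j=-\partial\bar\partial f_k^j$. Finally, $\omega_j\wedge\partial f_k^j=0$, and $-\sum_j\omega_j\wedge\bar\partial f_k^j$ is cancelled by $d\theta_k$. Counting types gives $I_k\in F^2$ and $I'_k\in\overline{F^1}$.

If $f(x_0)=0$, then $\int\omega\otimes df=-\int f\omega$ on loops at $x_0$. So $I_k'-I_k$ is the class of the closed form $\sum_jf_k^j\omega_j+\theta_k$. The number in the lemma is thus
\[
\sum_{j,k}\int_Cf_k^j\,\omega_j\wedge\omega^k .
\]
We have $f_k^j(x)=\frac i\pi\int_Cg_C(x,\cdot)\,\omega_k\wedge\omega^j+c_k^j$ for some constants $c_k^j$. These contribute $\sum_jc_j^j$. This sum is zero, because $\sum_jf_j^j=0$ and $\int g_C(x,\cdot)\mu=0$.
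\end{proof}

\begin{prop}\label{PropKZ}
If $\cC\to S$ has a section, then $\varphi(\cC_{x(T)})\in\cF$.
\end{prop}
\begin{proof}
Take the section as base point. The spaces $E$ then form an admissible VMHS on $S$ \cite{Ha2}. Its graded pieces are subvariations, hence direct summands, of tensor powers of $\mathbb H$. Work in real flat frames along the branch. By Lemma~\ref{LemmaVMHS} and (G3), the spaces $F^2E$ and $\overline{F^1}E$ have bases with coordinates in $\cG$. Likewise we can take the $\omega_j$ with coordinates in $\cG$. Then the $\omega^j$ and $a_k$ have coordinates in $\cF$.

The conditions on $(I_k,I_k')$ thus form a linear system over $\cF$. It is solvable for each large $T$. By (G1), the ranks of its matrices over $\cF$ equal their ranks at large $T$. So it is solvable over $\cF$, and Lemma~\ref{LemmaKZ} gives the result.
\end{proof}

\section{Proof of the main theorem}\label{SectionProof}
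Retain the notation of \S\ref{SubsectionResults}. Replacing $S$ by a connected finite cover multiplies $I(n)$ by the degree, for all large $n$. Shrinking $S$ changes only finitely many $I(n)$. Neither operation affects {\tt (Hyp)}. So we may assume the following.
\begin{itemize}
\item $t$ is finite \'etale from $S$ onto an open subset $U$ of $\mathbb A^1_\BQ$.
\item $\pi\colon\cC\to S$ has a section and extends to a stable curve over the smooth compactification $\bar S$.
\item $\det\pi_*\omega_{\cC/S}$ has a nowhere vanishing section $s$ over $S$.
\end{itemize}
Let $Z$ be the set of geometric points of $\bar S\setminus S$. For $z\in Z$, let $\Gamma_z$ be the polarized metrized dual graph of the fiber at $z$.

\subsection{Local invariants}
Zhang attaches invariants $\epsilon,\varphi,\lambda$ to a polarized metrized graph. They are homogeneous of degree one in the edge lengths, and rational when the lengths are rational. We have $\epsilon\ge0$. By Cinkir \cite{Ci}, $\varphi>0$ unless the graph is a point. The invariants $\varphi$ and $\lambda$ are also defined for compact Riemann surfaces, where we put $\epsilon=0$.

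Let $C$ be a curve with a stable model over a number field $k$. Write $\epsilon(C),\varphi(C),\lambda(C)$ for the sums of the local invariants over the finite places $v$, with weight $\log N(v)$, and over the complex embeddings, divided by $[k:\BQ]$. By \cite{Z93} and \cite[Thm.~1.3.1 and \S1.4]{Z10},
\begin{equation}\label{EqZhang}
\omega^2=\omega_a^2+\epsilon,\qquad
\omega_a^2=\frac{2g-2}{2g+1}(h+\varphi),\qquad
h^\flat:=\frac{g-1}{6(2g+1)}\,h=h_{\mathrm{Fal}}-\lambda .
\end{equation}
Here $h_{\mathrm{Fal}}$ is the stable Faltings height, defined with the Hodge metric $\|\cdot\|$.

To each $I\in\{h^\flat,\varphi,\epsilon\}$ we attach a function $u_I$ on $S(\BC)$ and rational numbers $c_{I,z}$:
\[
\begin{array}{c|c|c}
I&u_I(x)&c_{I,z}\\ \hline
h^\flat&-\log\|s(x)\|-\lambda(\cC_x(\BC))&\ord_z(s)-\lambda(\Gamma_z)\\
\varphi&\varphi(\cC_x(\BC))&\varphi(\Gamma_z)\\
\epsilon&0&\epsilon(\Gamma_z)
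\end{array}
\]
If $g=2$ then $h=0$, as for every hyperelliptic curve \cite{GS}. So we use $h^\flat$ only when $g\ge3$. We need two analytic results.

\begin{enumerate}
\item[(A)] (Hain--Reed \cite{HR}, de Jong \cite{dJ}.) Let $\nu$ be the Ceresa normal function. It is admissible, and its variation is the primitive part of $\bigwedge^3R^1\pi_*\BQ(2)$. We have $i\partial\bar\partial u_{h^\flat}=\kappa_g\,\omega_\nu$ for a constant $\kappa_g>0$.
\item[(B)] (de Jong--Shokrieh \cite{dJS}.) Let $\tau$ be a local coordinate at $z\in Z$. The invariants $\lambda$ and $\varphi$ of the Riemann surface $\cC_\tau$ equal $-\lambda(\Gamma_z)\log|\tau|$ and $-\varphi(\Gamma_z)\log|\tau|$, up to $o(\log|\tau|)$.
\end{enumerate}
A local generator $s_0$ of the extended Hodge bundle at $z$ satisfies $\log\|s_0\|=o(\log|\tau|)$. So (B) gives
\begin{equation}\label{EqAsymptotic}
u_I=-c_{I,z}\log|\tau|+o(\log|\tau|)\qquad\text{for }I\in\{h^\flat,\varphi\}.
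\end{equation}

For $T\in U(\BC)$, define
\begin{equation}\label{EqPhi}
\Phi_I(T)=\sum_{x\in S(\BC),\ t(x)=T}u_I(x)+\sum_{z\in Z,\ t(z)\ne\infty}c_{I,z}\log|T-t(z)| .
\end{equation}

\begin{lemma}\label{LemmaInF}
The germ of $\Phi_I$ at $+\infty$ on the real axis belongs to $\cF$.
\end{lemma}
\begin{proof}
Consider one branch of $t^{-1}$, on its geometric component of $S$. For $h^\flat$, Proposition~\ref{PropPotential} applies by (A) and \eqref{EqAsymptotic}. For $\varphi$, apply Proposition~\ref{PropKZ}. Each $\log|T-t(z)|$ lies in $\cG$, since it is a primitive of an element of $\Qbar(T)$.
\end{proof}

\subsection{The finite places}
\begin{prop}\label{PropFinite}
There is an integer $N\ge1$ such that, with $\Lambda=\sum_{p\mid N}\BQ\log p$, we have $I(n)-\Phi_I(n)\in\Lambda$ for $I\in\{h^\flat,\varphi,\epsilon\}$ and all integers $n\in U(\BQ)$.
\end{prop}
\begin{proof}
For each prime $p$, fix an embedding $\Qbar\subseteq\Qbar_p$ and normalize $v_p(p)=1$. For $x\in S(\Qbar)$, let $\Gamma_{x,p}$ be the reduction graph of $\cC_x$, with lengths measured by $v_p$. Let $v_p(s(x))$ be the valuation of $s(x)$ relative to the stable model. According to the three cases, let $\ell_p(x)$ be
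\[
v_p(s(x))-\lambda(\Gamma_{x,p}),\qquad \varphi(\Gamma_{x,p}),\qquad \epsilon(\Gamma_{x,p}).
\]
This is a rational number. The fiber $t^{-1}(n)$ is Galois stable, so
\begin{equation}\label{EqLocalSum}
I(n)=\sum_{t(x)=n}u_I(x)+\sum_p\log p\sum_{t(x)=n}\ell_p(x).
\end{equation}

Choose $N$ so that the following hold over $\BZ[1/N]$. The curve $\bar S$ has a smooth projective model, finite over $\mathbb P^1$ via $t$. The closure $\mathcal Z$ of $\bar S\setminus S$ is \'etale over $\BZ[1/N]$, and the finite values $t(z)$ are integral. The stable curve extends over the model and is smooth outside $\mathcal Z$. The divisor of $s$ is supported on $\mathcal Z$.

Let $p\nmid N$. For distinct $x,z\in\bar S(\Qbar_p)$, let $m(x,z)$ be their intersection multiplicity on the model, measured by $v_p$. We claim that
\begin{equation}\label{EqLinear}
\ell_p(x)=\sum_{z\in Z}c_{I,z}\,m(x,z).
\end{equation}
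Both sides vanish unless $x$ has the same reduction as some $z\in Z$, which is then unique. In that case let $\varpi$ be a local equation of $\mathcal Z$. Each node of the closed fiber is given \'etale locally by $XY=a$, where $a$ vanishes only along $\mathcal Z$. The model is regular, so $a$ is a unit times $\varpi^e$ with $e\ge1$. Thus the node persists along $\mathcal Z$. It gives an edge of length $e$ in $\Gamma_z$ and an edge of length $e\,m(x,z)$ in $\Gamma_{x,p}$. So $\Gamma_{x,p}$ is $\Gamma_z$ scaled by $m(x,z)$. Also $v_p(s(x))=\ord_z(s)\,m(x,z)$. Now \eqref{EqLinear} follows from homogeneity.

By the projection formula, $\sum_{t(x)=n}m(x,z)$ equals $v_p(n-t(z))$ if $t(z)\ne\infty$. It equals $0$ if $t(z)=\infty$, because $n$ is an integer. Let $O\subseteq Z$ be a Galois orbit on which $t$ is finite. Then $c_{I,z}$ has a constant value $c_O$ on $O$, and $f_O(n)=\prod_{z\in O}(n-t(z))$ is a non-zero rational number. So the primes $p\nmid N$ contribute to \eqref{EqLocalSum} the amount
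\[
\sum_Oc_O\sum_{p\nmid N}v_p(f_O(n))\log p\equiv\sum_Oc_O\log|f_O(n)|\pmod\Lambda .
\]
The right side is the second sum in \eqref{EqPhi}. The primes $p\mid N$ contribute an element of $\Lambda$.
\end{proof}

\subsection{Growth at infinity}
Put $c_I=\sum_{z\in Z}c_{I,z}$, and let $I\in\{h^\flat,\varphi\}$. Suppose that $t$ has ramification index $e$ at $z$. Then $e$ branches approach $z$, and on each of them $|\tau|^e$ is comparable to $|T-t(z)|$, or to $|T|^{-1}$ if $t(z)=\infty$. Hence \eqref{EqAsymptotic} gives
\begin{equation}\label{EqGrowth}
\begin{aligned}
\Phi_I(T)&=o(\log|T-a|)&&\text{as }T\to a\in\BC\setminus U(\BC),\\
\Phi_I(T)&=c_I\log|T|+o(\log|T|)&&\text{as }T\to\infty .
\end{aligned}
\end{equation}

\begin{lemma}\label{LemmaPositive}
Let $g\ge3$. If the Ceresa normal function is not locally constant, then $c_{h^\flat}>0$. If it is locally constant, then $\Phi_{h^\flat}$ is constant and $c_{h^\flat}=0$.
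\end{lemma}
This vanishing criterion for $c_{h^\flat}$ is due to de Jong--Shokrieh \cite{dJS}. We include the short proof.
\begin{proof}
By (A), $\Phi_{h^\flat}$ is subharmonic on $U(\BC)$, with $i\partial\bar\partial\Phi_{h^\flat}=\kappa_g\,t_*\omega_\nu$. By the first line of \eqref{EqGrowth}, it extends to a subharmonic function on $\BC$. If $c_{h^\flat}\le0$, it is bounded above by $o(\log|T|)$, hence constant, and so $\omega_\nu=0$. Conversely, if $\omega_\nu=0$, it extends to a harmonic function on $\BC$ with logarithmic growth. Such a function is constant.
\end{proof}

\subsection{End of the proof}\label{SubsectionEnd}
\begin{proof}[Proof of Theorem~\ref{ThmMain}]
By \eqref{EqZhang}, each of $h,\omega_a^2,\omega^2$ is a linear combination of $h^\flat,\varphi,\epsilon$ with non-negative rational coefficients. Let $\Phi$ be the same combination of $\Phi_{h^\flat},\Phi_\varphi,\Phi_\epsilon$, omitting the first if $g=2$. Then $\Phi\in\cF$ by Lemma~\ref{LemmaInF}, and $I(n)-\Phi(n)\in\Lambda$ for large $n$ by Proposition~\ref{PropFinite}. By Theorem~\ref{ThmCriterion}, it suffices to show that $\lim\Phi(T)/\log T>0$.

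For $\Phi_{h^\flat}$ and $\Phi_\varphi$ this limit is $c_{h^\flat}\ge0$ and $c_\varphi\ge0$, respectively. For $\Phi_\epsilon$ it is non-negative by \eqref{EqPhi}. If $I=h$, we conclude by Lemma~\ref{LemmaPositive}.

If $I$ is $\omega_a^2$ or $\omega^2$, we need $c_\varphi>0$ or $c_{h^\flat}>0$. If the stable curve over $\bar S$ has a singular fiber, then $c_\varphi>0$. Otherwise it is a complete non-isotrivial family of smooth curves. Then $g\ge3$, because $\mathcal M_2$ is affine, and $c_{h^\flat}$ is the degree of the Hodge bundle. This degree is positive by Torelli's theorem and the ampleness of the Hodge line bundle on $\mathcal A_g$.
\end{proof}

If $g\ge 3$ and the Ceresa normal function is locally constant, then Lemma~\ref{LemmaPositive} and Proposition~\ref{PropFinite} place all but finitely many $h(n)$ in one coset of $\Lambda$. This proves the assertion made after Theorem~\ref{ThmMain}.

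\section{Applications}\label{SectionApp}

\subsection{Curves over $\BQ$}
Let $Y$ be $\mathbb P^2$ or a Hirzebruch surface over $\BQ$. Consider a Lefschetz pencil over $\BQ$ in a very ample system $|C|$ of genus $g\ge3$. Its vanishing cycles are conjugate and span $H_1(C,\BQ)$, so the singular fibers are irreducible. There are $e(Y)+C^2+4g-4$ of them, where $e(Y)$ is the Euler number. The graph of each is one loop of length $1$, which has $\lambda=g/(8g+4)$ \cite{Z10}. The Hodge bundle has degree $g$. So, up to the degree of the cover made in \S\ref{SectionProof},
\begin{equation}\label{EqLefschetz}
c_{h^\flat}=\frac{g}{8g+4}\bigl(4g+8-e(Y)-C^2\bigr).
\end{equation}
When this is positive, {\tt (Hyp)} holds for $h$ by Lemma~\ref{LemmaPositive}. For plane curves of degree $d$ the bracket equals $(d-3)^2$. Thus Theorem~\ref{ThmPencil}(ii) applies to every Lefschetz pencil of plane curves of degree $d\ge4$ over $\BQ$.

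\begin{proof}[Proof of Corollary~\ref{CorSpan}]
Apply Theorem~\ref{ThmMain} with $S=U$, $D=1$, $W=\BQ$ and arbitrary $k$. It remains to find one pencil over $\BQ$ satisfying {\tt (Hyp)} in each genus. For $\omega^2$ and $\omega_a^2$, take any non-isotrivial hyperelliptic pencil.

For $h$, use trigonal curves. If $g=2b-2$ with $b\ge3$, take bidegree $(3,b)$ on $\mathbb P^1\times\mathbb P^1$. If $g=2d-5$ with $d\ge4$, take plane curves of degree $d$ with a point of multiplicity $d-3$, on the blow-up of that point. In both cases $e(Y)=4$ and $C^2=3g+6$. So the bracket in \eqref{EqLefschetz} equals $g-2>0$.
\end{proof}

\subsection{Subvarieties of $\mathcal M_g$}
Let $g\ge3$. The first Betti stratum of the Ceresa normal function is Zariski closed, by Gao--Zhang \cite{GZ1}, \cite[Thm.~1.1]{GZ2}. It is a proper subset of $\mathcal M_g$, because the Betti rank is $3g-3$ \cite{GZ1,Ha4}. Let $\mathcal M_g^{\mathrm{amp}}$ be its complement. By definition, the normal function is not locally constant on any curve that meets $\mathcal M_g^{\mathrm{amp}}$. So {\tt (Hyp)} holds for $h$ in every non-isotrivial family with at least one fiber in this dense open set.

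\begin{cor}
Let $X\subseteq\mathcal M_g$ be an irreducible subvariety over $\Qbar$ of positive dimension, with $g\ge2$. The points of $X(\Qbar)$ at which $\omega^2$ and $\omega_a^2$ are irrational are Zariski dense in $X$. If $g\ge3$ and $X$ meets $\mathcal M_g^{\mathrm{amp}}$, the same holds for $h$.
\end{cor}
\begin{proof}
Each dense open subset of $X$ contains a curve defined over a number field. In the second case we can choose this curve to meet $\mathcal M_g^{\mathrm{amp}}$. Some smooth affine curve $S$ dominating it carries a family. View $S$ as a connected curve over $\BQ$, and choose $t$. By Hilbert's irreducibility theorem, $t^{-1}(n)$ is a single Galois orbit for all $n$ outside a set of density zero. For such $n$ the terms of \eqref{EqTrace} are equal. Now apply Theorem~\ref{ThmMain}.
\end{proof}

\section{A discussion towards transcendence}\label{SectionDiscussion}
Two limitations come from \S\ref{SectionCriterion}. First, Theorem~\ref{ThmG} says nothing about $\log n$ or the field $F$, so a relation at a single isolated $n$ cannot be excluded. Second, the threshold in Corollary~\ref{CorG} depends on $D$. We thus show that $I(n)$ is almost never algebraic of degree $\le D$, for each fixed $D$, but not that it is transcendental.

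\begin{ques}
In Theorem~\ref{ThmPencil}, is the exceptional set finite? Are the numbers transcendental for almost all $n$?
\end{ques}

\end{document}
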